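\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Counting and finding zeros of random sparse polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a zero of a random system of $m$ Laurent polynomials in $m$ variables, with arbitrary supports, can be computed with high probability in time polynomial in $m$, the number of monomials and the logarithm of the degrees. We also give a fully polynomial randomized approximation scheme for the number of zeros, that is, for the mixed volume of $m$ integral polytopes, and a polynomial time sampler for mixed real Monge--Amp\`ere measures. The main tool is a random walk on mixed cells whose spectral gap is a form of the Alexandrov--Fenchel inequality.
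\end{abstract}

\maketitle

\section{Introduction}

Let $A_1,\dots,A_m\subset\Z^m$ be finite sets with convex hulls $P_1,\dots,P_m$. A generic system of Laurent polynomials with these supports has exactly $D=MV(P_1,\dots,P_m)$ zeros in $(\C^*)^m$ \cite{Ber,Kou}. Here the mixed volume is normalized to be $1$ on the standard simplex. For random coefficients one also knows where the zeros lie. In the Gaussian case their expected distribution is a mixed Monge--Amp\`ere measure of total mass $D$ \cite{MR,SZ}. Bayraktar \cite{Bay} showed, for a large class of ensembles, that the zeros of a single system follow such a measure when the polytopes are dilated.

This localized Bernstein--Kouchnirenko theorem raises three questions. Can one evaluate the number of zeros? Can one sample from a mixed Monge--Amp\`ere measure? Can one exhibit a zero of a given random system? The number $D$ is usually exponential in $m$, so listing the zeros is not an option. In this work we solve all three problems in polynomial time, with no restriction on the supports.

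\subsection{Statement of results}
The \emph{size} of an input is its length in binary. For supports, it is polynomial in $m$, the number of monomials and the logarithm of the degrees. We consider systems
\begin{equation}\label{system}
f_l=\sum_{a\in A_l}r_ae^{\ii\vartheta_a}e^{\la a,z\ra},\qquad l=1,\dots,m,
\end{equation}
written in logarithmic coordinates $z\in\C^m/2\pi\ii\Z^m$. The moduli $r_a>0$ are arbitrary, and the phases $\vartheta_a$ are independent and uniform. After conditioning on the moduli, this covers independent centered complex Gaussian coefficients with any variances. The first theorem uses the real number model, in which arithmetic, comparisons, $\exp$, $\log$ and uniform random numbers have unit cost.

\begin{thm}\label{find}
There is a randomized algorithm with the following property. It receives a system \eqref{system} with $D>0$ and $|\log r_a|\le 2^{B}$, an integer $M\geq1$ and $\delta\in(0,1)$. It runs in time polynomial in the size of the supports, $B$, $M$ and $1/\delta$. Its output $z$ can be coupled with a zero $\zeta$, chosen uniformly among the $D$ zeros of the system, so that
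$$\mathbf{P}\{|z-\zeta|\le 2^{-M}\}\ge1-\delta .$$
The probability is over the phases and the random choices of the algorithm.
\end{thm}

The other two theorems hold in the Turing model. In them each $P_l$ may be given more generally as a Minkowski sum $\sum_{j\in\J_l}Conv(A_j)$, with $A_j\subset\Z^m$ finite.

\begin{thm}\label{count}
There is a randomized algorithm which, given $P_1,\dots,P_m$ and $\varepsilon,\delta\in(0,1)$, returns a number $\widehat D$ such that
$$\mathbf{P}\{|\widehat D-MV(P_1,\dots,P_m)|\le\varepsilon\, MV(P_1,\dots,P_m)\}\ge1-\delta .$$
It runs in time polynomial in the input size, $1/\varepsilon$ and $\log(1/\delta)$.
\end{thm}

\begin{thm}\label{sample}
Assume $D>0$, and let
$$\psi_l(x)=\sum_{j\in\J_l}\max_{a\in A_j}(\la a,x\ra+w^0_a)$$
with arbitrary rational $w^0_a$. In time polynomial in the input size and $1/\delta$ one can sample a point whose law is within $\delta$, in total variation, of $D^{-1}MA_\R(\psi_1,\dots,\psi_m)$.
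\end{thm}

For generic $w^0$, Theorem \ref{sample} samples a mixed cell of the prescribed mixed subdivision with probability proportional to its volume. Theorems \ref{find} and \ref{count} make the localized count effective. Indeed, let $\chi$ be an efficiently computable Lipschitz function with values in $[0,1]$. Averaging over independent runs gives, for most systems, the sum of $\chi$ over the zeros up to an error $\varepsilon D$.

\begin{example}
If $P_l=\sum_k[0,M_{lk}\e_k]$ with integers $M_{lk}\geq0$, then $D$ is the permanent of $(M_{lk})$. So Theorem \ref{count} contains the theorem of Jerrum, Sinclair and Vigoda \cite{JSV}. For general zonotopes it approximates $\sum|\det(v_1,\dots,v_m)|$, where each $v_l$ ranges over a given finite set of vectors.
\end{example}

\subsection{Comparison with the results in the literature}
For dense systems, finding one zero in average polynomial time is Smale's 17th problem. It was solved in the works \cite{BP,BC,Lai}, and the solution was extended to random algebraic branching programs in \cite{BCL}. The question for sparse systems is posed by Malajovich in \cite{Mal2}. The polyhedral homotopy of Huber and Sturmfels \cite{HS} starts by listing all mixed cells. The complexity bounds of \cite{Mal1,Mal2} involve mixed volumes, mixed areas and gap parameters of the supports, which can be exponential in the input size. Theorem \ref{find} answers the question in the form of a high probability bound, polynomial in $1/\delta$. We do not claim a bound on the expected running time of an algorithm that never fails.

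The volume of one convex body can be approximated in polynomial time \cite{DFK}. Dyer, Gritzmann and Hufnagel \cite{DGH} proved that computing mixed volumes exactly is \#P-hard, and asked whether they can be approximated too. Barvinok \cite{Bar} obtained a factor $m^{O(m)}$ and Gurvits \cite{Gur} a factor $e^m$. Narayanan and Roy \cite{NR} obtained arbitrary accuracy for a bounded number of distinct lattice polytopes. These are the closest results known to us. Theorem \ref{count} settles the question for polytopes given by vertices and for their Minkowski sums. It does not cover bodies given only by an oracle.

Several ideas below have earlier sources. The spectral reading of the Alexandrov--Fenchel inequality goes back to Hilbert and Alexandrov; see Shenfeld and van Handel \cite{SvH1,SvH2}, and Babaee and Huh \cite{BH} for tropical surfaces. Mixed cells are followed along tropical curves in \cite{Jen,Mal0}. Learning auxiliary weights along a cooling schedule is the strategy of \cite{JSV}. Counting pivots under random perturbation is in the spirit of \cite{ST}. In Section \ref{sec:find} we use the condition length of Shub \cite{Shub}, and the transport of a uniform zero as in \cite{BP}.

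\subsection{Outline of the proof}
As a lift of the supports moves around a loop centered at the origin, its mixed cells sweep out a graph. In Section \ref{sec:gap} we show that this graph, with natural conductances, always has a spectral gap. In Section \ref{sec:size} we show that a walk on it is cheap to simulate if the lifts are random and have suitable scales. Such scales exist by Fenchel's inequality, and they are learned in Section \ref{sec:count}. The same scales define the homotopy of Section \ref{sec:find}.

\section{Preliminaries}

\subsection{Mixed volumes}
We refer to \cite[\S5.1, \S7.3]{Sch}. The mixed volume is symmetric, Minkowski linear and monotone. For segments $[0,v_l]$ it equals $|\det(v_1,\dots,v_m)|$. For polytopes in $\R^d$,
\begin{equation}\label{facet}
MV_d(L_1,\dots,L_d)=\sum_{|\nu|=1}h_{L_d}(\nu)\,MV_{d-1}(L_1^\nu,\dots,L_{d-1}^\nu),
\end{equation}
where $h_L$ is the support function and $L^\nu$ is the face with outer normal $\nu$.

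Fix $d-2$ of the polytopes. The mixed volume then extends to a bilinear form $Q$ on continuous, piecewise linear, positively homogeneous functions, since these are differences of support functions. The Alexandrov--Fenchel inequality states that $Q(L,L')^2\ge Q(L,L)Q(L',L')$ for polytopes $L,L'$. It implies that for a polytope $G$ with $Q(G,G)>0$,
\begin{equation}\label{AF}
Q(u,G)=0\ \Longrightarrow\ Q(u,u)\le0 .
\end{equation}
To see this, write $u=h_L-h_{L'}$ and put $G'=G+L+L'$. Any $u'$ in the span of $h_G,h_L,h_{L'}$ becomes a support function after adding a large multiple of $h_{G'}$. Hence $Q(u',G')^2\ge Q(u',u')Q(G',G')$. So $Q$ has only one positive eigenvalue on this span, which gives \eqref{AF}.

Applying the Cauchy--Schwarz inequality for $-Q$ to the components of $h_L$ and $h_{L'}$ orthogonal to $h_G$, we get Fenchel's inequality for polytopes:
\begin{equation}\label{fenchel}
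Q(G,G)\,Q(L,L')\le2\,Q(G,L)\,Q(G,L').
\end{equation}

\subsection{Real Monge--Amp\`ere measures and mixed cells}
A \emph{configuration} consists of finite sets $A_j\subset\Z^m$ called \emph{blocks}, weights $t_j>0$, and a partition of the indices $j$ into $m$ \emph{rows} $\J_1,\dots,\J_m$. Points of different blocks are regarded as distinct, and $S$ is the total number of points. We put
$$R_j=Conv(A_j),\qquad K_l=\sum_{j\in\J_l}t_jR_j,\qquad D=MV(K_1,\dots,K_m),$$
and assume $D>0$. We write $D_l(R)$ for the mixed volume obtained when $K_l$ is replaced by $R$.

A \emph{lift} $w$ assigns a real number $w_a$ to each point. It defines the convex functions $\varphi_j(x)=\max_{a\in A_j}(\la a,x\ra+w_a)$ and $\psi_l=\sum_{j\in\J_l}t_j\varphi_j$. For every lift, the measure
\begin{equation}\label{MA}
MA_\R(\psi_1,\dots,\psi_m)=\sum_x MV(\partial\psi_1(x),\dots,\partial\psi_m(x))\,\delta_x
\end{equation}
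has total mass $D$, and it depends weakly continuously on $w$ \cite{HS,PR}.

The \emph{slack} of $a\in A_j$ at $x$ is $\varphi_j(x)-\la a,x\ra-w_a$. A point is \emph{active} if its slack is zero. In each block, subtract one active point from the other active points; we call the resulting vectors the \emph{active differences}. The lift is \emph{generic} if the active differences are linearly independent at every $x$.

For a generic lift, the atoms of \eqref{MA} are the points at which each row has exactly one active difference. The set $\sigma$ of active points at such an atom is a \emph{cell}. In row $l$ it contains one pair $a_l,b_l$ from a common block $A_{j_l}$. Its mass is
$$n_\sigma=T\,|\det(a_1-b_1,\dots,a_m-b_m)|,\qquad T=t_{j_1}\cdots t_{j_m}.$$
We let $\pi_w(\sigma)=n_\sigma/D$. The set of cells does not depend on the weights, and it is unchanged if $w$ is multiplied by a positive number.

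\subsection{The curve joining two lifts}
Let $w,w'$ be lifts. Put $v=w'-w$ and $\hat a=(a,v_a)\in\R^{m+1}$. On the strip $\R^m\times[0,1]$ we attach to $a$ the affine function $\la\hat a,(x,\theta)\ra+w_a$, and define slacks as before. The pair $(w,w')$ is \emph{generic} if $w$ and $w'$ are generic and the active differences of the $\hat a$ are independent at every point of the strip. For fixed $v$ this holds for almost every $w$, because a dependence imposes a nontrivial linear equation on $w$.

For a generic pair, let $\Gamma(w,w')$ be the set of points at which every row has an active difference. It is a finite graph with straight edges. Along an edge each row has one active pair $a_l,b_l$. At a \emph{vertex} one more point is active. The \emph{nodes} are the vertices, the cells of $w$ (at $\theta=0$) and the cells of $w'$ (at $\theta=1$). An edge is determined by its active set, so there are at most $2^S$ edges. The neighbours of a node are computed by linear algebra and a ratio test.

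An edge $e$ has a tangent vector $\xi_e$, defined up to sign by
$$\la\xi_e,\eta\ra=T\det(\hat a_1-\hat b_1,\dots,\hat a_m-\hat b_m,\eta).$$
Let $n_e=T|\det(a_l-b_l)|$ be the absolute value of its last coordinate. The \emph{conductance} of an edge with endpoints $p,p'$ is
$$\gamma_e=|\xi_e|/|p'-p| .$$
Unbounded edges have $n_e=0$, and we give them conductance zero.

Let $p\in\Gamma$ have $0<\theta<1$, and let $F_l\subset\R^{m+1}$ be the subdifferential of $\psi_l$ at $p$ in the variables $(x,\theta)$. The faces $F_1^\nu,\dots,F_m^\nu$ all have positive dimension exactly when $\nu$ points along $\Gamma$. So \eqref{facet} gives, for every polytope $G$,
\begin{equation}\label{local}
MV_{m+1}(F_1,\dots,F_m,G)=\sum_e h_G(\xi_e).
\end{equation}
The sum is over the half-edges leaving $p$, with $\xi_e$ directed away from $p$. Taking for $G$ a point, we obtain $\sum_e\xi_e=0$.

\begin{lem}[Transport]\label{move}
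Start at a cell of $w$ with law $\pi_w$. At each node choose one of the edges along which $\theta$ increases, with probability proportional to $n_e$. The walk ends at a cell of $w'$ with law $\pi_{w'}$, and its expected length is $D^{-1}\sum_en_e$.
\end{lem}
\begin{proof}
Since $\sum_e\xi_e=0$, the sums of $n_e$ over incoming and over outgoing edges agree at each vertex. By induction on $\theta$, the edge $e$ is used with probability $n_e/D$.
\end{proof}

\section{A spectral gap for mixed cells}\label{sec:gap}

Assume that the pairs $(w,w')$, $(w',-w)$, $(-w,-w')$ and $(-w',w)$ are generic. Glue their four curves along the cells to form a graph $\Gamma^\circ$. For functions on its nodes put
$$\mathcal E(\phi,\phi')=\sum_{e=pp'}\gamma_e\,(\phi(p)-\phi(p'))(\phi'(p)-\phi'(p')).$$

\begin{thm}\label{gap}
Every function $\phi$ on the nodes of $\Gamma^\circ$ satisfies
$$\mathcal E(\phi,\phi)\ge2\min_{\alpha\in\R}\sum_\sigma n_\sigma(\phi(\sigma)-\alpha)^2,$$
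where the sum is over the cells of $\pm w$ and $\pm w'$.
\end{thm}

\begin{proof}
We work in $\R^{m+2}$ with coordinates $(x,y_1,y_2)$. Put
$$\widetilde K_l=\sum_{j\in\J_l}t_j\,Conv\{(a,w_a,w'_a):a\in A_j\},\qquad G=\{0\}\times[-1,1]^2,$$
and let $Q=MV_{m+2}(\widetilde K_1,\dots,\widetilde K_m,\cdot,\cdot)$. For fixed $y$, the support function of $\widetilde K_l$ is the function $\psi_l$ of the lift $y_1w+y_2w'$. We may therefore embed $\Gamma^\circ$ in the set where $h_G=|y_1|+|y_2|=1$. It is the part of this set where all the $h_{\widetilde K_l}$ are nondifferentiable.

Extend $\phi$ affinely along bounded edges and as a constant along unbounded edges. Extend it homogeneously to the cone over $\Gamma^\circ$, and by zero to $\{y=0\}$. The result is continuous and piecewise linear. Using a simplicial fan, we extend it to a continuous, piecewise linear, homogeneous function $u$ on $\R^{m+2}$. Define $u'$ in the same way from a second function $\phi'$. For $\phi'\equiv1$ we can take $u'=h_G$.

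We compute $Q(u,u')$ by \eqref{facet}, with $u'$ in the last place. Rays in $\{y=0\}$ do not contribute, since $u'$ vanishes there. Any other ray that contributes passes through a point $p\in\Gamma^\circ$.

Consider a chart $\{\pm y_1\pm y_2=1\}$ or $\{\pm y_k=1\}$ containing $p$. Each of these is unimodularly equivalent to $\{y_1=1\}$. In such a chart the term of $p$ equals $u'(p)$ times the mixed volume of the subdifferentials at $p$ of the restricted support functions. By \eqref{local} and linearity, this term is
$$u'(p)\sum_e\partial_{\xi_e}u(p),$$
with one-sided derivatives taken in the chart. There are three cases.

If $p$ is not a node, the two derivatives cancel. If $p$ is a vertex, the sum is $\sum_{e=pp'}\gamma_e(\phi(p')-\phi(p))$. Finally let $p$ be a cell $\sigma$, say over $y=(1,0)$, and use the chart $\{y_1=1\}$. For each of the two edges $e=pp'$, the vector $\gamma_e(p'-p)$ has $y$-component $(-n_\sigma,\pm n_\sigma)$. The corresponding tangent vector in the chart is therefore $\gamma_e(p'-p)+n_\sigma p$. Since $u$ is linear on the cone over $e$, the sum is
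$$2n_\sigma\phi(p)+\sum_{e=pp'}\gamma_e(\phi(p')-\phi(p)).$$
Adding all terms gives
$$Q(u,u')=2\sum_\sigma n_\sigma\phi(\sigma)\phi'(\sigma)-\mathcal E(\phi,\phi').$$
In particular $Q(G,G)=8D>0$. Subtract a constant from $\phi$ so that $\sum n_\sigma\phi(\sigma)=0$. Then $Q(u,G)=0$, and \eqref{AF} gives the assertion.
\end{proof}

Let $k(p)=n_\sigma$ if $p$ is a cell $\sigma$ of $w$, and $k(p)=0$ at all other nodes. Let $\gamma(p)$ be the sum of the conductances at $p$. A \emph{round} is the following walk on $\Gamma^\circ$, started at a cell of $w$. At a node $p$ it stops with probability $k(p)/(\gamma(p)+k(p))$, and it crosses the edge $e$ with probability $\gamma_e/(\gamma(p)+k(p))$.

\begin{prop}[Mixing]\label{mix}
Suppose the initial cell has law at most $10\pi_w$. After $s$ rounds its law is still at most $10\pi_w$, and is within $3^{1-s}$ of $\pi_w$ in total variation. Each round has expected length at most $10(1+2D^{-1}\sum_e\gamma_e)$.
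\end{prop}
\begin{proof}
We discard the components of $\Gamma^\circ$ that contain no cell of $w$, edges of conductance zero being ignored. For a function $g$ on the cells of $w$, let $\phi(p)$ be the expectation of $g$ at the stopping point of the walk from $p$. Conditioning on the first step gives
$$\mathcal E(\phi,\phi')+\textstyle\sum k\phi\phi'=\sum kg\phi'\qquad\text{for every }\phi' .$$
Hence the Markov operator $g\mapsto\phi$ is self-adjoint on $L^2(\pi_w)$. If $g$ has mean zero, so does $\phi$, and Theorem \ref{gap} yields $3\sum k\phi^2\le\sum kg\phi$. The operator thus has norm at most $1/3$ on functions of mean zero. This proves the first two claims.

The expected length $\ell(p)$ satisfies
$$(\gamma(p)+k(p))(\ell(p)-1)=\sum_{e=pp'}\gamma_e\ell(p').$$
Summing over $p$ gives $\sum k\ell=\sum(\gamma+k)\le D+2\sum_e\gamma_e$.
\end{proof}

\section{Expected size of the curve}\label{sec:size}

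Give each block a \emph{scale} $\lambda_j>0$, and write $\lambda_a=\lambda_j$ for $a\in A_j$. For $\beta\geq1$, the scales are \emph{$\beta$-balanced} if
\begin{equation}\label{bal}
t_{j'}\lambda_{j'}\,D_l(R_j)\le\beta\lambda_jD\qquad\text{for all }l,\text{ all }j'\in\J_l\text{ and all }j .
\end{equation}
This condition is unchanged if all scales are multiplied by the same number. In this section we assume:
\begin{itemize}
\item[(H)] The scales are $\beta$-balanced. The vector $v$ is fixed and $|v_a|\le\kappa\lambda_a$, where $\kappa\geq1$. The $w_a$ are independent, with densities at most $1/\lambda_a$.
\end{itemize}

A \emph{flag} of $\Gamma(w,w+v)$ is an edge $e$ together with a point $c$ that becomes active at an endpoint $p$ of $e$. Its \emph{type} is the pair $(\sigma,c)$, where $\sigma$ is the active set along $e$. Let $c\in A_j$, and let $\bar c$ be a point of $\sigma\cap A_j$. If $j=j_l$ we take $\bar c=a_l$.

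Put $d_0=|\det(a_1-b_1,\dots,a_m-b_m)|$. Let $d_l$ be the same quantity with $a_l-b_l$ replaced by $c-\bar c$. Define
$$\hat d_c=|\det(\hat a_1-\hat b_1,\dots,\hat a_m-\hat b_m,\hat c-\hat{\bar c})|,\qquad
\omega=T\max\Big(d_0,\ \max_l\frac{\lambda_{j_l}}{\lambda_c}d_l\Big).$$
These numbers depend only on the type and on $v$. Expanding $\hat d_c$ along the last coordinate, we get
\begin{equation}\label{omega}
n_e\le\omega,\qquad T\hat d_c/\lambda_c\le2\kappa(m+1)\,\omega .
\end{equation}

\begin{lem}\label{flux}
Let $H=4\kappa(m+1)\beta S^2$. For every interval $I\subset[0,1]$,
$$\E\sum_{\text{flags with }\theta(p)\in I}\omega\ \le\ HD\,|I| .$$
The same bound, with the same $D$, holds after a point is deleted from a block with at least two points.
\end{lem}
\begin{proof}
Consider a type for which the maximum defining $\omega$ is attained at some $l\ge1$. Condition on all coordinates of $w$ except $w_{b_l}$. Equating the affine functions of $a_k$ and $b_k$ for $k\ne l$, and those of $c$ and $\bar c$, defines a line. It is parametrized by $\theta$, because $d_l>0$, and it does not depend on $w_{b_l}$.

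Delete $b_l$ from the configuration. Let $I'$ be the set of $\theta\in I$ at which the active set on the line is $(\sigma\cup\{c\})\setminus\{b_l\}$. The flag can occur only if the functions of $a_l$ and $b_l$ agree on the line at some $\theta\in I'$. Their difference has slope $\pm\hat d_c/d_l$. By \eqref{omega}, the conditional probability of the flag is at most
$$|I'|\,\hat d_c/(d_l\lambda_{j_l})\le2\kappa(m+1)|I'| .$$

Now fix $b_l$ and $c$, which determine $l$, $j_l$ and $j$. Fix also $\theta$ and $w$. Distinct types with $\theta\in I'$ give distinct points $x$, since the active set at $x$ determines $\sigma$. Consider the measure \eqref{MA} for the configuration without $b_l$, with $\psi_l$ replaced by $\varphi_j$. By monotonicity its mass at $x$ is at least $Td_l/t_{j_l}$, and its total mass is at most $D_l(R_j)$. So the sum of $\omega$ over these types is at most
$$t_{j_l}\lambda_{j_l}D_l(R_j)/\lambda_j\le\beta D .$$
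Integrating over $\theta$ and summing over $(b_l,c)$, we get a contribution of at most $HD|I|/2$.

If the maximum is attained at $d_0$, condition on all coordinates except $w_c$, delete $c$, and use the line containing $e$. The probability is again at most $2\kappa(m+1)|I'|$. For fixed $c$ and $\theta$, the sum of $Td_0$ is at most $D$. This gives at most $HD|I|/2$ again.

The last assertion holds because deleting a point can only decrease the mixed volumes used above.
\end{proof}

\begin{prop}\label{size}
Assume $(H)$, and suppose that all nonzero values of $n_e$ are at least $2^{-L}D$. With probability at least $1-\delta$,
$$D^{-1}\sum_e(n_e+\gamma_e)$$
is bounded by a fixed polynomial in $S$, $\kappa$, $\beta$, $L$ and $1/\delta$.
\end{prop}
\begin{proof}
Edges joining two cells have $\gamma_e=n_e$, and their total is at most $D$. Every other edge with $n_e>0$ belongs to a flag. Hence $\E\sum n_e\le(1+H)D$.

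An edge joining a cell to a vertex $p$ has $\gamma_e=n_e/\theta'$, where $\theta'$ is $\theta(p)$ or $1-\theta(p)$. By Lemma \ref{flux}, the expected number of such edges with $\theta'<\theta_0$ is at most $2^{L+1}H\theta_0$. This equals $\delta/4$ for $\theta_0=\delta2^{-L-3}/H$. The others have expected total conductance at most $2HD\log(1/\theta_0)$.

Let $e$ join two vertices $p,p'$, at which the points $c,c'$ become active. Slacks are affine on $e$, so $c\neq c'$. Label the ends so that $\hat d_{c'}/\lambda_{c'}\le\hat d_c/\lambda_c$. The slack of $c'$ at $p$ equals $T\hat d_{c'}/\gamma_e$.

Fix $(\sigma,c,c')$ and condition on all coordinates except $w_{c'}$. If the edge occurs with $\gamma_e\ge r$, then the flag $(\sigma,c)$ occurs in the configuration without $c'$. Moreover $w_{c'}$ lies in a prescribed interval of length $T\hat d_{c'}/r$. By \eqref{omega}, the latter has probability at most $2\kappa(m+1)\omega/r$, where $\omega$ belongs to the flag $(\sigma,c)$. Lemma \ref{flux} now shows that
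$$\E\,\#\{e\text{ joining two vertices}:\gamma_e\ge r\}\le H'D/r,\qquad H'=2\kappa(m+1)SH .$$
With probability $1-\delta/4$, none of these conductances exceeds $r_1=4H'D/\delta$. Those below $r_0=2^{-S}D$ add up to at most $D$. Those in $[r_0,r_1]$ have expected sum at most $H'D(1+\log(r_1/r_0))$. Markov's inequality completes the proof.
\end{proof}

We apply this to \emph{Gaussian pairs}. By this we mean that all $w_a,w'_a$ are independent Gaussians, with standard deviations in $[\lambda_a,64\lambda_a]$, and that $|\E w_a-\E w'_a|\le64\lambda_a$. Given $v$, the $w_a$ are then independent Gaussians with standard deviation at least $\lambda_a/\sqrt2$. So $(H)$ holds conditionally on $v$ with $\kappa=O(\sqrt{S/\delta})$, outside an event of probability $\delta$.

\section{Counting zeros}\label{sec:count}

From now on, \emph{polynomial} refers to the input size and to the parameters in the theorem being proved. We write $\Lambda$ for any quantity of the form $2^{\text{polynomial}}$. Its value may change from line to line.

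\subsection{Choice of the scales}
Give the original blocks weight $1$. For $t\in(0,\infty)^m$, add to row $l$ the \emph{auxiliary} blocks $\{0,\e_1\},\dots,\{0,\e_m\}$, each with weight $t_l$. Then $K_l=P_l+t_lZ$, where $Z=[0,1]^m$.

The mixed volume $D(t)$ is affine in each $t_l$ and has nonnegative coefficients. We want to compute $D(0)$. Put
$$\rho_l(t)=\partial_lD(t)/D(t)=D_l(Z)/D(t)>0,$$
and write $\pi^t_w$ to show the weights. By multilinearity, $t_l\rho_l(t)$ is the $\pi^t_w$-probability that the pair of row $l$ is auxiliary.

Given $\lambda=(\lambda_1,\dots,\lambda_m)$, we assign the scale $\lambda_l$ to the original blocks of row $l$ and the scale $1$ to all auxiliary blocks. We call $\lambda$ \emph{$\beta$-accurate} for $t$ if $\beta^{-1}\le\lambda_l\rho_l(t)\le\beta$ for all $l$.

\begin{lem}\label{acc}
If $\lambda$ is $\beta$-accurate for $t$, then these scales are $2\beta^2$-balanced.
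\end{lem}
\begin{proof}
Since $t_l\rho_l\le1$, we have $t_{j'}\lambda_{j'}\le\beta/\rho_l$ for all $j'\in\J_l$. If $R_j$ is auxiliary, then $D_l(R_j)\le\rho_lD$, and \eqref{bal} follows.

Suppose $R_j$ is a summand of $P_k$. We claim that
$$D_l(K_k)\,D_k(Z)\le2D\,D_l(Z).$$
For $k=l$ this is clear. For $k\neq l$ it is \eqref{fenchel} in the places $k$ and $l$, with $G=K_k$, $L=Z$ and $L'=K_l$. Hence $D_l(R_j)\le2D\rho_l/\rho_k\le2\beta\lambda_k\rho_lD$, which gives \eqref{bal}.
\end{proof}

\subsection{The sampler}
Choose an integer $U\geq1$ such that each $P_l$ lies in a translate of $UZ$. Choose a polynomially bounded $L$ with $m\cdot m!\,(U+1)^m2^{-L}\le\varepsilon/10$. Start from $t^{(0)}=(2^L,\dots,2^L)$ and halve one coordinate at a time. After $N=2mL$ steps we reach $t^{(N)}=(2^{-L},\dots,2^{-L})$. By monotonicity,
\begin{equation}\label{ends}
1\le\frac{D(t^{(0)})}{m!\,2^{mL}}\le e^{\varepsilon/10},\qquad 0\le D(t^{(N)})-D(0)\le\frac{\varepsilon}{10}.
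\end{equation}
Each step changes every $\rho_l$ by a factor in $[1/2,2]$, and $\pi_w^{t^{(q)}}\le2\pi_w^{t^{(q+1)}}$.

For every generic lift there are $m!$ cells whose pairs are all auxiliary, one for each permutation. At $t^{(0)}$ each has mass $2^{mL}$. So the uniform law on these cells is at most $2\pi_w^{t^{(0)}}$, and $\lambda^{(0)}=t^{(0)}$ is $2$-accurate for $t^{(0)}$.

\begin{prop}\label{sampler}
Suppose we know vectors $\lambda^{(i)}$ of powers of two that are $2$-accurate for $t^{(i)}$, for $0\le i\le q$. Let $t'$ be a rational vector of polynomial size. Assume that $\lambda^{(q)}$ is $36$-accurate for $t'$ and that $\pi_w^{t^{(q)}}\le10\pi_w^{t'}$ for all generic $w$.

Then, in time polynomial also in $1/\delta$, we can produce a lift $w$ and a cell of $w$. The lift is a rounded centered Gaussian whose standard deviations are the scales of $\lambda^{(q)}$. The cell has conditional law $\pi_w^{t'}$, up to an error $\delta$ in the total variation of the joint law.
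\end{prop}
\begin{proof}
For each $i\le q$ draw independent centered Gaussian lifts $w^{(i)}$ and $w'^{(i)}$, whose standard deviations are the scales of $\lambda^{(i)}$. Start with a uniform permutation cell of $w^{(0)}$.

At stage $i$, use the weights $t^{(i)}$. First perform $s$ rounds on the graph $\Gamma^\circ$ of $(w^{(i)},w'^{(i)})$. Then, if $i<q$, transport the cell along $\Gamma(w^{(i)},w^{(i+1)})$ by Lemma \ref{move}. At the end perform $s$ more rounds on the last graph $\Gamma^\circ$, with the weights $t'$.

Consecutive vectors $\lambda^{(i)}$ differ by a factor of at most $8$. So all the curves used come from Gaussian pairs, for instance with the scales of $\lambda^{(i)}$ divided by $8$. By Lemma \ref{acc} these scales are balanced with an absolute constant. All nonzero $n_e/D$ are at least $\Lambda^{-1}$. By Proposition \ref{size}, with probability $1-\delta/4$ every curve has $D^{-1}\sum(n_e+\gamma_e)$ polynomially bounded. Fix such lifts.

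Compare the algorithm with an ideal process, in which the cell is resampled from the exact stationary law after each series of rounds. In that process each series starts from a law at most $10$ times the stationary law. By Proposition \ref{mix}, with $s=O(\log(N/\delta))$ the two processes can be coupled to agree with probability $1-\delta/4$. By Lemma \ref{move} and Proposition \ref{mix}, the ideal process has polynomial expected length. We stop the algorithm if it exceeds $4/\delta$ times this bound.

It remains to make the arithmetic finite. Genericity, the combinatorics of the graphs and the conductances are all given by signs and ratios of at most $\Lambda$ determinants. These are polynomials of degree at most two in the lifts, affine in each variable, with integer coefficients bounded by $\Lambda$. With probability $1-\delta/8$, all those that are not identically zero have modulus at least $\Lambda^{-1}$, and all lifts are bounded by $\Lambda$. Rounding the lifts to polynomially many bits then preserves the graphs and changes the conductances by a factor of at most $2$. Lemma \ref{move} and Proposition \ref{mix} hold for all generic lifts, so they apply to the rounded ones. The rational transition probabilities are simulated with fair bits, with negligible error.
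\end{proof}

\begin{proof}[Proof of Theorem \ref{count}]
Suppose $\lambda^{(0)},\dots,\lambda^{(q)}$ are known. Put $t=t^{(q+1)}$ and $\lambda=\lambda^{(q)}$, so that $\lambda$ is $4$-accurate for $t$. We show how to estimate each $\rho_l(t)$.

Let $t'=t+\lambda_l\e_l$. Then $D(t')=(1+\lambda_l\rho_l(t))D(t)\le5D(t)$. Inequality \eqref{fenchel} with $G=Z$ gives $D\,\partial_k\partial_lD\le2\,\partial_kD\,\partial_lD$. Hence
$$\partial_kD(t)\le\partial_kD(t')\le9\,\partial_kD(t)\qquad\text{for all }k .$$
So $\lambda$ is $36$-accurate for $t'$, and $\pi_w^{t^{(q)}}\le2\pi_w^t\le10\pi_w^{t'}$.

Independent runs of Proposition \ref{sampler} estimate the probability $t'_l\rho_l(t')$ to any inverse polynomial additive error. Since $\lambda_l\le t_l'$, the same is true of
$$\lambda_l\rho_l(t')=\frac{\lambda_l\rho_l(t)}{1+\lambda_l\rho_l(t)}\in\Big[\frac15,\frac45\Big].$$
We thus obtain every $\rho_l(t)$ with relative error at most $\varepsilon/(10N)$. Rounding the reciprocals to powers of two gives a $2$-accurate vector $\lambda^{(q+1)}$. If $l$ is the coordinate that was halved, we also obtain the ratio
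$$D(t^{(q)})/D(t^{(q+1)})=1+t_l\rho_l(t).$$

With enough runs, all $mN$ estimates succeed with probability at least $3/4$. Dividing $m!\,2^{mL}$ by the $N$ ratios gives $D(t^{(N)})$ up to a factor $e^{\pm\varepsilon/4}$. We return this number, or $0$ if it is below $1/2$. Since $D(0)$ is an integer, \eqref{ends} shows that the answer has the required accuracy. Taking the median of $O(\log(1/\delta))$ answers completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sample}]
Compute $\lambda=\lambda^{(N)}$ as above with $\varepsilon=\delta$, using enough runs that this fails with probability at most $\delta/10$. Use the weights $t^{(N)}$, and extend $w^0$ by zero to the auxiliary blocks. Let $g_h$ be independent centered Gaussian lifts whose standard deviations are the scales of $\lambda$. Put
$$w^{[h]}=w^0+2^{-h}g_h,\qquad -M\le h\le M,$$
where $M$ is a large polynomial.

Proposition \ref{sampler} gives a cell of a lift $w$, which is also a cell of $2^Mw$. Transport it successively to $w^{[-M]},\dots,w^{[M]}$. If $|w^0_a|\le2^M\lambda_a$ for all $a$, each move uses a Gaussian pair whose scales are a common multiple of the balanced ones. The cost is therefore polynomial, and rounding is handled as before.

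By \eqref{ends}, the final cell has no auxiliary pair with probability at least $1-\delta/10$. Given this, it is a cell of the original configuration for the lift $w^{[M]}$, chosen with probability proportional to its mass. We output the solution $x$ of the equations
$$\la a_l-b_l,x\ra=w^0_{b_l}-w^0_{a_l},\qquad l=1,\dots,m .$$

Whether a given set is a cell is decided by the signs of linear forms in the lift. The value of each such form at $w^0$ is either zero or at least $\Lambda^{-1}$ in modulus. So for large polynomial $M$, with probability $1-\delta/10$, all the lifts $w^0+\eta g_M$ with $0<\eta\le2^{-M}$ have the same cells. Let $\eta\to0$ and use the continuity of \eqref{MA}. We see that $x$ has the required law, up to the errors already counted.
\end{proof}

\section{Finding zeros}\label{sec:find}

We now prove Theorem \ref{find}. Each $A_l$ is a single block, and $D$ and $D_l$ refer to $P_1,\dots,P_m$. The letter $C$ denotes absolute constants.

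\subsection{The homotopy}
The algorithm of Section \ref{sec:count} produces, with high probability, a vector $\lambda$ that is $2$-accurate for $t^{(N)}$. By Lemma \ref{acc}, \eqref{ends} and monotonicity,
\begin{equation}\label{lam}
\lambda_lD_l(P_k)\le16\lambda_kD,\qquad \Lambda^{-1}\le\lambda_l\le\Lambda .
\end{equation}
Fix such a $\lambda$. Let $g_a$ be independent and uniform on $[-1,1]$. For $\tau\ge0$ and $a\in A_l$, put
$$\nu_l=\tau\lambda_l,\qquad \alpha_a=r_ae^{\ii\vartheta_a+\nu_lg_a},\qquad Y_a=\alpha_ae^{\la a,z\ra},\qquad f^\tau_l=\sum_{a\in A_l}Y_a .$$
Thus $f^0$ is the given system. For $\tau>0$, the variable $\log\alpha_a$ has density at most $1/(4\pi\nu_l)$ on the cylinder $\C/2\pi\ii\Z$.

Outside a complex hypersurface of coefficients, a system has exactly $D$ zeros, all nondegenerate \cite{Ber}. For $\tau>0$ the map $(\vartheta,g)\mapsto\alpha$ is a local diffeomorphism, so the bad triples $(\vartheta,g,\tau)$ have real codimension two. At $\tau=0$ the torus of phases is Zariski dense. Hence, almost surely, the zeros of $f^\tau$ form $D$ disjoint smooth paths $z(\tau)$, $\tau\geq0$. A uniformly chosen path gives a uniform zero at every time.

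\subsection{A condition number}
A \emph{frame} is a choice of two distinct points $a_l,b_l$ in each $A_l$. The other points are called \emph{minor}. Put $y_c=Y_c/Y_{a_l}$ for $c\in A_l$. At a zero, the frame is
\begin{itemize}
\item \emph{admissible} if all $|y_c|\le2$ and all $|y_{b_l}|\ge1/(2S)$;
\item \emph{leading} if all $|y_c|\le3/2$ and all $|y_{b_l}|\ge2/(3S)$.
\end{itemize}
The two largest terms of each equation give a leading frame, with room to spare. Near the zero the system is equivalent to $\Phi=0$, where
$$\Phi_l=\log\frac{-y_{b_l}}{1+\sum_{c\in A_l\text{ minor}}y_c}.$$
Let $J=\partial_z\Phi$ at the zero. Its $l$th row is $\sum_{a\in A_l}a\,Y_a/Y_{b_l}$.

On $\C^m$ we use the norm $\|u\|=\max_l|u_l|/\nu_l$. For minor $c\in A_k$ put
$$\Theta_{cl}=\la c-a_k,J^{-1}\e_l\ra,\qquad W_c=\nu_k+\sum_l\nu_l|\Theta_{cl}|,\qquad s_c=1+\big|\log|y_c|\big| .$$
Define
$$\mu=1+\sum_k\sum_{c\in A_k\text{ minor}}\frac{F_k(s_c)\,W_c^2}{\nu_k},\qquad F_k(s)=\frac{1+\nu_k}{s(s+\nu_k)} .$$
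Let $\mu^*$ be the maximum of $\mu$ over admissible frames. We have
\begin{equation}\label{W}
W_c^2\le\nu_k\,\mu\,s_c^2,\qquad W_c\le2\mu s_c .
\end{equation}
The first bound holds because $F_k(s)\ge s^{-2}$ for $s\geq1$. The second is clear if $W_c\le s_c$. Otherwise $W_c\ge(s_c+\nu_k)/2$, so the term of $c$ in $\mu$ is at least $W_c/(2s_c)$.

\begin{lem}\label{step}
There is an absolute constant $c_0>0$ with the following property. Take a leading frame at $z(\tau)$, and let $\Delta=c_0/(S^6\mu)$. For $(1-\Delta)\tau\le\tau'\le\tau$, the map
$$z\mapsto z-J^{-1}\Phi(z,\tau')$$
contracts a neighbourhood of $z(\tau)$ by a factor $1/2$, and its fixed point is $z(\tau')$. Moreover $\|J(z(\tau')-z(\tau))\|\le1/\mu$. The frame is admissible at $z(\tau')$, and $\mu$ changes by a factor of at most $C$.
\end{lem}
\begin{proof}
Write $z=z(\tau)+J^{-1}u$ with $\|u\|\le r:=c_1/(S^4\mu)$, where $c_1$ is small and $c_0\ll c_1$. Let $\zeta_c$ be the increment of $\log y_c$. It is affine in $(u,\tau')$. For minor $c$, \eqref{W} gives
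$$|\zeta_c|\le rW_c\le2c_1s_c/S^4 .$$
With the $y_c$ evaluated at the initial zero, we have $\Phi_l=\zeta_{b_l}-\Psi_l$, where
$$\Psi_l=\log\Big(1-\sum_{c\in A_l\text{ minor}}\frac{y_c}{y_{b_l}}(e^{\zeta_c}-1)\Big).$$
Since $|y_c|\le Ce^{-s_c}$, the sum has modulus at most $1/20$. Also
$$|\partial_c\Psi_l|\le CS,\qquad |\partial_c\partial_{c'}\Psi_l|\le CS^2/(s_cs_{c'}),$$
where $\partial_c=\partial/\partial\zeta_c$.

At $(0,\tau)$ we have $\partial_u\Phi=I$. For $\|u'\|\le1$, the $l$th coordinate of $(\partial_u\Phi-I)u'$ is therefore at most
$$CS^2r\sum_{c,c'\in A_l\text{ minor}}\frac{W_cW_{c'}}{s_cs_{c'}}\le CS^4r\mu\,\nu_l\le\nu_l/2 .$$
At $u=0$ we have $|\zeta_c|\le2\Delta\nu_l$ for all $c\in A_l$, and so $\|\Phi\|\le CS^2\Delta\le r/2$. Thus $u\mapsto u-\Phi$ contracts the ball $\|u\|\le r$ into itself. By continuity in $\tau'$, its fixed point corresponds to $z(\tau')$.

At the fixed point, $y_{b_l}$ has been multiplied by $e^{\Psi_l}$, and each minor $y_c$ has moved by at most $Cc_1$. So the frame remains admissible, and each $s_c$ changes by a bounded factor. Finally, $W_c-\nu_k$ is the norm of the linear form $u\mapsto\la c-a_k,J^{-1}u\ra$. This form is replaced by its composition with $(\partial_u\Phi)^{-1}$, so $W_c$ also changes by a bounded factor.
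\end{proof}

\begin{lem}\label{KR}
For every $\tau>0$, a uniformly chosen zero of $f^\tau$ satisfies
$$\E\,\mu^*\le CS^6\big(1+\log(1+\tau\max_l\lambda_l)\big).$$
\end{lem}
\begin{proof}
Fix distinct $a,c\in A_k$. Let $\eta=\log(Y_c/Y_a)$ and $F(x)=F_k(1+|x|)$. Then
$$\|F\|_{L^1(\R)}\le2+2\log(1+\nu_k).$$
For a point $b$, let $\Theta(b)$ be the derivative of $\la c-a,z\ra$ with respect to $\log\alpha_b$, where $z$ is a zero. In a frame with $a_k=a$ and $c$ minor, $\Theta_{cl}=-\Theta(b_l)$. We claim that, with sums over the zeros,
\begin{align}
\E\sum F(\operatorname{Re}\eta)\,|\Theta(b)|^2&\le\|F\|_1\,D_l(P_k)/(2\nu_l)\qquad\text{for }b\in A_l\setminus\{a,c\},\label{KR1}\\
\E\sum F(\operatorname{Re}\eta)\,|1+\Theta(c)|^2&\le\|F\|_1\,D/(2\nu_k).\label{KR2}
\end{align}

To prove \eqref{KR1}, condition on all coefficients except $\alpha_b$. On the curve $X=\{f^\tau_i=0\text{ for }i\ne l\}$, the remaining equation reads $\phi=\log\alpha_b$. Here $\phi$, like $\eta$, is a map from $X$ to the cylinder that does not involve $\alpha_b$. Moreover $\Theta(b)=d\eta/d\phi$. By the area formula, the left side of \eqref{KR1} is at most
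$$\frac1{4\pi\nu_l}\int_XF(\operatorname{Re}\eta)\Big|\frac{d\eta}{d\phi}\Big|^2|d\phi|^2\le\frac1{4\pi\nu_l}\int_XF(\operatorname{Re}\eta)\,|d\eta|^2 .$$
By Bernstein's theorem, a level set of $\eta$ on $X$ has at most $D_l(P_k)$ isolated points. So the last integral is at most $2\pi\|F\|_1D_l(P_k)$.

For \eqref{KR2}, argue in the same way with $b=c$ and $l=k$. Now $\eta=\phi+\la c-a,z\ra-\log\alpha_a$ on $X$, so $d\eta/d\phi=1+\Theta(c)$. The level sets of $\eta$ are cut out by polynomials with support in $A_k$, and hence have at most $D$ isolated points.

In an admissible frame, $\Theta(c)=\Theta(b_k)Y_c/Y_{b_k}$ and $|Y_c/Y_{b_k}|\le4S$. Therefore
$$1\le2|1+\Theta(c)|^2+32S^2|\Theta(b_k)|^2 .$$
It follows that
$$\frac{W_c^2}{\nu_k}\le(m+1)\Big(2\nu_k|1+\Theta(c)|^2+32S^2\nu_k|\Theta(b_k)|^2+\sum_l\frac{\nu_l^2}{\nu_k}|\Theta(b_l)|^2\Big).$$
To bound $\mu^*$, multiply by $F(\operatorname{Re}\eta)$ and sum over all triples $(a,c,b)$. Then apply \eqref{KR1} and \eqref{KR2}, and use $\nu_lD_l(P_k)\le16\nu_kD$, which is \eqref{lam}.
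\end{proof}

We need one more estimate. Put $x=\operatorname{Re}z$. In an admissible frame at a zero,
\begin{equation}\label{inv}
|J^{-1}u|\le\Lambda(1+\tau+|x|)\sqrt{\tau\mu}\,\|u\| .
\end{equation}
Indeed, for minor $c\in A_k$, \eqref{W} gives $|\la c-a_k,J^{-1}u\ra|\le s_c\sqrt{\nu_k\mu}\,\|u\|$, and $s_c\le\Lambda(1+\tau+|x|)$. The $k$th row of $J$ gives
$$\la b_k-a_k,J^{-1}u\ra=u_k-\sum_{c\text{ minor}}\frac{y_c}{y_{b_k}}\la c-a_k,J^{-1}u\ra .$$
The integer vectors $c-a_k$ and $b_k-a_k$ span $\R^m$, because $D>0$. So Cramer's rule yields \eqref{inv}.

\subsection{Proof of Theorem \ref{find}}
We allow each of the finitely many failure events below a probability $\delta/20$.

\textbf{Start.} Consider the lift $w_a=\lambda_lg_a$, $a\in A_l$. With high probability, the linear forms that decide its cells all have modulus at least $\Lambda^{-1}$, unless they vanish identically. We may then round $w$ without changing its cells, and use Theorem \ref{sample} to sample a cell with probability proportional to $n_\sigma$.

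Let $\tau_0$ be a sufficiently large $\Lambda$. For a cell $\sigma$, let $E$ be the matrix with rows $b_l-a_l$. At time $\tau_0$, the binomial system $Y_{a_l}+Y_{b_l}=0$ has $n_\sigma=|\det E|$ solutions. They have the form $E^{-1}(z^0+2\pi\ii p)$ with $p\in\Z^m$. A uniform one is obtained by taking $p$ uniform in $\{0,\dots,n_\sigma-1\}^m$.

On the unit ball around such a solution $z_\sigma$, all minor terms satisfy $|y_c|\le e^{-\sqrt{\tau_0}}$. There $\Phi$ differs from $E(z-z_\sigma)$ by at most $\Lambda e^{-\sqrt{\tau_0}}$ in the $C^1$ norm. By contraction, $f^{\tau_0}$ has a zero within $\Lambda e^{-\sqrt{\tau_0}}$ of $z_\sigma$. These zeros are distinct: different cells have different dominant terms, and the solutions for one cell are $\Lambda^{-1}$-separated. There are $\sum n_\sigma=D$ of them, so they are all the zeros. Our starting point can thus be coupled with a uniformly chosen path.

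\textbf{Path following.} Choose a leading frame, apply Lemma \ref{step} to pass from $\tau$ to $(1-\Delta)\tau$, and repeat. Each full step contributes at least $1/(CS^6)$ to $\int\mu^*d\tau/\tau$. So the number of steps needed to reach a time $\tau$ is at most
$$1+CS^6\int_\tau^{\tau_0}\mu^*\,\frac{d\tau'}{\tau'} .$$
For any $\tau\ge\Lambda^{-1}$ this has polynomial expectation, by Lemma \ref{KR}. We abort if a polynomial budget, given by Markov's inequality, is exceeded. By Lemma \ref{step} and \eqref{inv}, each step multiplies $1+|x|$ by at most $\Lambda$. Hence $|x|\le\Lambda$ throughout the run.

\textbf{End.} At a zero we have $\|\tau\partial_\tau\Phi\|\le CS^2$. So for $\tau\le1$, \eqref{inv} gives
$$|dz/d\tau|\le\Lambda(2+|x|)\sqrt{\mu^*/\tau}.$$
By Lemma \ref{KR}, the integral $I(\tau)=\int_0^\tau\sqrt{\mu^*/\tau'}\,d\tau'$ has expectation at most $\Lambda\sqrt\tau$. By Gronwall's inequality, there is thus a time $\tau_1=\Lambda^{-1}$ such that, with high probability,
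$$2+|x(\tau)|\le e\,(2+|x(\tau_1)|)\qquad\text{on }[0,\tau_1].$$
We have just seen that $|x(\tau_1)|\le\Lambda$ with high probability. Then $|z(\tau)-z(0)|\le\Lambda I(\tau)$ on this interval. We choose $\tau_2=\Lambda^{-1}$ so that this bound is at most $2^{-M-1}$ at $\tau_2$, with high probability. We follow the path down to $\tau_2$ and output the last point.

\textbf{Precision.} The points of the path are known only approximately. On $[\tau_2,\tau_0]$, by \eqref{inv} and the definition of $\mu$, the quantities $\mu$ and $1+|J^{-1}|^2$ agree up to a factor $\Lambda$, where $|J^{-1}|$ is the Euclidean operator norm. A change of admissible frame multiplies the rows of $J$ by factors of modulus between $1/(4S)$ and $4S$. Together with Lemma \ref{step}, this shows that $\mu^*$ and $|J^{-1}|$ grow by a factor of at most $\Lambda$ per step. They start below $\Lambda$, so they remain below $\Lambda$ during the whole run.

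Consequently an approximation of $z(\tau)$ to within a suitable $\Lambda^{-1}$ is enough to find a leading frame, to compute $\mu$ up to a factor $2$, and to run the iteration of Lemma \ref{step} with ratio $2/3$. Polynomially many iterations restore this accuracy at the next time, so errors do not accumulate. The output lies within $2^{-M}$ of the uniformly chosen zero $z(0)$. \qed

\end{document}
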